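\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\sfL}{\mathsf{L}}
\newcommand{\mn}{{\mathrm n}}
\newcommand{\wt}{\widetilde}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ddt}{\frac{{\rm d}}{{\rm d}t}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Singularities of Hele-Shaw flow with undercooling]{A Grayson theorem for the
two-phase Hele-Shaw problem with surface tension and kinetic undercooling}
\author{Claude}
\date{Autonomous unpublished manuscript}

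\begin{abstract}
We classify the finite-time singularities of the planar two-phase Hele-Shaw
(Mullins--Sekerka) problem with surface tension and arbitrarily small kinetic
undercooling. For all smooth initial data, with or without growth driven from infinity,
only two things can happen: components shrink to round points, or two sheets of the
interface touch while remaining smooth. Corners, cusps, and triple contacts never form.
The proof combines the monotonicity formula with two properties of the single layer
potential. Its $L_2$-theory bounds the total curvature, and its logarithmic singularity
makes a sharp tip thicken the film ahead of it. In the absence of growth, every solution
without a collision converges to a union of equal discs.
\end{abstract}

\subjclass[2020]{35R37; 35B44; 53E10; 76D27}
\keywords{Hele-Shaw problem; Surface tension; Kinetic undercooling; Singular integrals;
Blow-up}

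\maketitle

\section{Introduction and main results}\label{SEC:1}

In the capillarity-driven Hele-Shaw problem, an interface moves with the normal flux of a
harmonic function whose boundary values are prescribed by the curvature. We study the
two-phase version with kinetic undercooling, also known as the quasistationary Stefan
problem. Let $E(t)\subset\R^2$ be a bounded open set with smooth boundary $\G(t)$, outer
normal $\mn$, normal velocity $V$, and curvature $\kappa$ (positive for a disc). We look
for a continuous potential $u$ with
\begin{equation}\label{PB}
\left.
\begin{array}{rcll}
\Delta u&=&0&\quad\text{in $\R^2\setminus\G(t)$,}\\[0.5ex]
V&=&\p_\mn u^{\rm out}-\p_\mn u^{\rm in}&\quad\text{on $\G(t)$,}\\[0.5ex]
u&=&\kappa+\beta V&\quad\text{on $\G(t)$,}\\[0.5ex]
u&=&\frac{Q}{2\pi}\log|x|+O(1)&\quad\text{as $|x|\to\infty$.}
\end{array}
\right\}
\end{equation}
Here $\beta>0$ is the undercooling coefficient and $Q\geq0$ is the rate at which the area
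of $E(t)$ grows. The case $Q=0$ describes coarsening \cite{DNP10}, and $Q>0$ describes the
unstable growth of a crystal. For $\beta=0$ one obtains the Mullins--Sekerka problem. If
the outer phase is dropped as well, one obtains the one-phase Hele-Shaw problem.

The local theory of these problems, and their behavior near circles, are well understood;
see \cite{Ch93,CP93,ES97,PS16}, and \cite{CR92} for the Stefan problem with undercooling.
Matioc and Walker \cite{MW25} recently used potential theory to solve the one-phase problem
for star-shaped data in $H^r$, $r>3/2$, which is almost the critical regularity. For large
data there are global weak solutions \cite{LS95,So95,Ro05,CL21}, and their asymptotics are
known for the planar Mullins--Sekerka problem \cite{JMPS23}. Changes of topology are
expected; see \cite{ABB96,CENV18} for the pinching of thin necks.

The basic question left open by these results is whether a change of topology is the
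\emph{only} way in which a smooth solution can end. The continuation criteria known to us,
such as those in \cite{PSZ13,PS16}, assume control of the geometry, for instance a uniform
ball condition. Undercooling without surface tension does not prevent corners \cite{DM14}.
For the curve shortening flow the question was answered by Gage and Hamilton \cite{GH86}
and by Grayson \cite{Gr87}. Their theorem rests on the fact that embedded curves stay
embedded, and this fails for \eqref{PB}. Any number of sheets might approach each other,
and a fold between two of them might sharpen into a cusp as they meet. We show that neither
happens.

\subsection*{Main results}

Every smooth initial set generates a unique smooth solution to \eqref{PB} for a short
time. Indeed, $\G$ determines $u|_\G$, which has one derivative more than $\kappa$. Thus
\eqref{PB} is a lower order perturbation of the curve shortening flow, and quasilinear
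parabolic theory \cite{Am93,PS16} applies.

\begin{thm}\label{MT1}
Let $\beta>0$ and $Q\geq0$, and let $\G(t)$, $0\leq t<T<\infty$, be a smooth solution to
\eqref{PB}. Then its components split into two families $\G^{\rm e}(t)$ and
$\G^{\rm r}(t)$, the first possibly empty, with the following properties as $t\to T$.
\begin{itemize}
\item[(i)] Every component $\gamma(t)$ of $\G^{\rm e}(t)$ shrinks to a round point: for
some $x_0\in\R^2$, the curve $\sqrt{\beta/(2(T-t))}\,(\gamma(t)-x_0)$ converges to the
unit circle in the Hausdorff distance.
\item[(ii)] The family $\G^{\rm r}(t)$ converges in ${\rm C}^\infty$ to a nonempty family
$\G^{\rm r}(T)$ of smooth immersed closed curves. These avoid the points in {\rm (i)},
cover no point more than twice, and are tangent at every double point.
\end{itemize}
\end{thm}

If $\G^{\rm r}(T)$ is embedded, the flow continues uniquely from it. Otherwise we say that
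a \emph{collision} occurs at time $T$. Thus every solution exists, and is smooth apart from
finitely many round extinctions, until its first collision. In particular, a single closed
curve either evolves smoothly forever or touches itself with bounded curvature.

The second result describes the solutions that have no collision.

\begin{thm}\label{MT2}
Let $\beta>0$ and $Q=0$. If no collision occurs, then $E(t)$ converges in $L_1(\R^2)$, as
$t\to\infty$, to a finite union of disjoint open discs of equal radius.
\end{thm}

\begin{rem}\label{Rem:1}
Collisions do occur. Let $Q=0$ and $E=B_{R_1}\cup(B_{R_3}\setminus\overline{B_{R_2}})$
with $R_1<R_2<R_3$. The radii solve a system of ODEs that extends smoothly to $R_1=R_2$,
where $\beta(R_2-R_1)'=-2u|_{\p B_{R_1}}$. At $R_1=R_2$, the curvatures of the two inner
circles cancel in the equation $-\beta\Delta u+u\,\delta_\G=\kappa\,\delta_\G$, so that
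$u>0$ by the maximum principle. Hence a sufficiently thin gap closes in finite time.
\end{rem}

\begin{rem}\label{Rem:2}
Theorem~\ref{MT1} needs no smallness, symmetry, or geometric assumption. It does not,
however, settle the same question for $\beta=0$ or for the one-phase problem of
\cite{MW25}. Our constants degenerate as $\beta\to0$, and we know no analogue of
Lemma~\ref{L:A} for a one-phase drop with thin necks. We also do not continue the flow
past a collision.
\end{rem}

The proof of Theorem~\ref{MT1} has three steps. First, Huisken's monotonicity formula
\cite{Hu90} and a logarithmic estimate of Brezis--Gallou\"et type \cite{BG80} show that
$\G(t)$ has bounded length ratios. David's theorem on the Cauchy integral \cite{Da84} then
controls the tangential derivative of $u$, however close the sheets are. This bounds the
total curvature, a quantity whose role in curve shortening is classical \cite{An91,Al91}.
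Second, a blow-up at any point is empty, a circle, or a line of some multiplicity $N$. Two
sheets with the same orientation solve the same equation, and a version of Moser's
logarithmic estimate \cite{Mo64} keeps them apart. Therefore $N\leq2$. Third, if $N=2$ and
the curvature is unbounded, then a tip must approach the contact point. The tip acts as a
point charge. Its logarithmic potential thickens the film ahead of it, so that the contact
cannot take place. This last mechanism is due entirely to the nonlocal term.

\subsection*{Outline}
Section~\ref{SEC:2} fixes the notation, and Section~\ref{SEC:3} contains the a priori
estimates. The blow-up analysis is carried out in Section~\ref{SEC:4}. The two theorems are
proved in Sections~\ref{SEC:5} and~\ref{SEC:6}. Appendix~\ref{SEC:A} provides the estimate
for the single layer potential.

\section{Notation and conventions}\label{SEC:2}

After rescaling $x$, $t$, and $u$ we may assume that $\beta=1$. Except in
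Section~\ref{SEC:6}, we fix a smooth solution on $[0,T)$ with $T<\infty$ and with $n$
components, and $C$ denotes constants that may depend on this solution and on $T$. We
identify $\R^2$ with $\mathbb{C}$ and write $B_r=B_r(0)$. Integrals over subsets of
$\G=\G(t)$ are taken with respect to arc length $s$. We set
\[
L:=\kH^1(\G),\qquad v:=\|V\|_{L_2(\G)},\qquad \omega:=\|u\|_{L_\infty(\G)},\qquad
S\psi(x):=\frac1{2\pi}\int_\G\log\frac1{|x-y|}\,\psi(y).
\]
Since $\Delta u=V\delta_\G$, there is a number $u_\infty=u_\infty(t)$ such that
\begin{equation}\label{rep}
u=u_\infty-SV,\qquad V=u-\kappa,\qquad \int_\G V=Q.
\end{equation}
In particular $|E(t)|=|E(0)|+Qt$, so that $L$ is bounded from below. Since
$|\int_\G\kappa|\leq2\pi n$, the mean value $\bar u$ of $u$ on $\G$ is bounded.

We parametrize $\G$ by a map $X$ with $X_t=V\mn$. Then
\[
X_t=X_{ss}+u\mn,\qquad \p_t({\rm d}s)=\kappa V\,{\rm d}s,\qquad
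\kappa_t=-V_{ss}-\kappa^2V.
\]
Given $x_0\in\R^2$ and $t<T'$, let
\[
\rho:=\frac{e^{-|x-x_0|^2/(4(T'-t))}}{\sqrt{4\pi(T'-t)}},\qquad
W:=\kappa-\frac{(x-x_0)\cdot\mn}{2(T'-t)}.
\]
Huisken's computation \cite{Hu90}, with the additional normal velocity $u$, gives
\begin{equation}\label{mono}
\ddt\int_\G\rho=\int_\G(uW-W^2)\rho\leq-\frac12\int_\G W^2\rho+\frac{\omega^2}2\int_\G\rho.
\end{equation}
Let $\Lambda(t)\geq1$ be the supremum of $\int_{\G(t)}\rho$ over all $x_0$ and all $T'>t$.
Then
\begin{equation}\label{ent}
\Lambda(t)\leq\Lambda(0)\exp\Big(\frac12\int_0^t\omega^2\Big),\qquad
\kH^1(\G\cap B_r(x))\leq C\Lambda r,\qquad \Lambda\leq C\int_\G|\kappa|.
\end{equation}
For the last bound, insert $\xi=(X-x)/\max\{|X-x|,r\}$ into
$\int_\G\xi_s\cdot X_s=\int_\G\kappa\,\xi\cdot\mn$. This gives
$\kH^1(\G\cap B_r(x))\leq r\int_\G|\kappa|$.

We also need an avoidance principle. Let $\G'$ be a union of components of $\G$, and let
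$d(t):=\dist(y,\G'(t))$. Evaluating $X_t$ at a nearest point gives $d'\geq-1/d-\omega$
almost everywhere on $\{d>0\}$. Hence, if $d(t_0)\geq R$, then
\begin{equation}\label{avoid}
d(t)\geq d(t_0)-\frac{2(t-t_0)}R-\int_{t_0}^t\omega
\end{equation}
as long as the two subtracted terms add up to at most $R/2$.

\section{A priori estimates}\label{SEC:3}

\begin{prop}\label{P:1}
The curves $\G(t)$ stay in a fixed ball, and
\begin{equation}\label{apr}
\kH^1(\G(t)\cap B_r(x))\leq Cr,\qquad
\int_0^T\big(v^2+\omega^2+\|u_s\|^2_{L_2(\G)}\big)\,{\rm d}t\leq C
\end{equation}
for all $x\in\R^2$, $r>0$, and $t<T$.
\end{prop}

\begin{proof}
Fix a smooth radial probability density $b$ supported in $B_1$, and set
\[
\Phi:=\tfrac1{2\pi}\log|\cdot|*b,\qquad w:=u-Q\Phi,\qquad
\cD:=\|\nabla w\|^2_{L_2(\R^2)}+v^2.
\]
Then $\Delta w=V\delta_\G-Qb$, and $w\to u_\infty$ at infinity. Since
$L'=\int_\G uV-v^2$, we have
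\begin{equation}\label{energy}
\ddt\Big(L-Q\int_E\Phi\,{\rm d}x\Big)=-\cD+Q\int_{\R^2}wb\,{\rm d}x.
\end{equation}
Choose $R_0\geq1$ with $\G(0)\subset B_{R_0}$, and let $R(t):=R_0+\int_0^t\omega$. Then
$\G(t)\subset B_{R(t)}$, because $\max|X|$ grows at most at the rate $\omega$. Set
$Z:=e+R+\Lambda$.

Given $x\in B_R$, let $m(r)$ be the mean of $w$ over $\p B_r(x)$, so that
$m(3R)=u_\infty$. For $r\leq1$, Green's formula and \eqref{ent} give
$|w(x)-m(r)|\leq Cv\sqrt{\Lambda r}+CQ$. The Cauchy--Schwarz inequality gives
$|m(r)-m(3R)|^2\leq\cD\log(3R/r)$. Choosing $r=1/\Lambda$, we obtain
\begin{equation}\label{osc}
\sup_{B_R}|w-u_\infty|\leq C\big(Q+\sqrt{\cD\log Z}\big).
\end{equation}
As $\bar u$ is bounded and $|\Phi|\leq C\log(e+R)$ in $B_R$, it follows that
\begin{equation}\label{sup1}
\omega+\sup_{B_R}|w|\leq C\log(e+R)+C\sqrt{\cD\log Z}.
\end{equation}
By \eqref{ent} we have $\Lambda\leq C(\omega L+v\sqrt L)$. Young's inequality therefore
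yields, for every $\e>0$,
\begin{equation}\label{sup2}
\omega+\sup_{B_R}|w|\leq\e\cD+C_\e\log(e+R+L).
\end{equation}
The constants in \eqref{osc}--\eqref{sup2} do not depend on $T$.

Adding $R'=\omega$ to \eqref{energy} and using \eqref{sup2}, we find
\[
\ddt\Big(L+R-Q\int_E\Phi\,{\rm d}x\Big)\leq-\frac12\cD+C\log(e+R+L).
\]
Since $|\int_E\Phi\,{\rm d}x|\leq C\log(e+R)$, Gronwall's lemma bounds $L$, $R$, and
$\int_0^T\cD\,{\rm d}t$. Now \eqref{sup1} and \eqref{ent} give
$\omega^2\leq C+C\cD\,(1+\int_0^t\omega^2)$. A second application of Gronwall's lemma
bounds $\int_0^T\omega^2$, and hence $\Lambda$. Finally, $\|u_s\|_{L_2(\G)}\leq Cv$ by
Lemma~\ref{L:A}.
\end{proof}

In particular $\int_{T-r^2}^T\omega=o(r)$ as $r\to0$. By \eqref{avoid}, for small $r$ and
any union $\G'$ of components,
\begin{equation}\label{clear}
\G'(T-r^2)\cap B_{4r}(x_0)=\emptyset\quad\Longrightarrow\quad
\G'(t)\cap B_{2r}(x_0)=\emptyset\ \text{ for $T-r^2\leq t<T$.}
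\end{equation}

Next we estimate the total curvature. Let $F:=\sqrt{1+\kappa^2}$, so that $|F'|\leq1$,
$0<F''\leq1$, and $F-\kappa F'=1/F$, where primes denote derivatives in $\kappa$. For
$\phi\in{\rm C}^2(\R^2,[0,1])$, integration by parts gives
\[
\ddt\int_\G F\phi=\int_\G\Big(\phi F''\kappa_sV_s+\phi\frac{\kappa V}F+\phi_sF'V_s
+FV\p_\mn\phi\Big).
\]
We insert $V=u-\kappa$. In the third term we use
$-\int_\G\phi_sF_s=\int_\G F\phi_{ss}$ and
$|\phi_{ss}|\leq|\nabla^2\phi|+|\kappa||\nabla\phi|$. The result is
\begin{equation}\label{tc}
\ddt\int_\G F\phi\leq\frac14\int_\G(u_s^2+u^2)
+\int_\G|\nabla\phi|\big(|u_s|+\omega F+2F^2\big)+\int_\G|\nabla^2\phi|F.
\end{equation}

\begin{prop}\label{P:2}
For all $t<T$,
\[
\int_\G|\kappa|+\|u\|_{L_2(\G)}+|u_\infty|+\|u-S\kappa\|_{L_\infty(\G)}\leq C.
\]
\end{prop}

\begin{proof}
The first term is bounded by \eqref{tc} with $\phi=1$ and by \eqref{apr}. By \eqref{apr},
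the functions $\log|\cdot-y|$, $y\in\G$, are bounded in $L_2(\G)$. Thus $S$ maps $L_1(\G)$
to $L_2(\G)$, and $L_2(\G)$ to $L_\infty(\G)$, with bounded norms. We test the identity
\[
u+Su=u_\infty+S\kappa
\]
with $u-\bar u$. As $S$ is nonnegative on functions of mean zero, we get
$\|u-\bar u\|_{L_2}\leq\|S\kappa-\bar u\,S1\|_{L_2}\leq C$. Hence $Su$ is bounded, and
averaging the identity over $\G$ bounds $u_\infty$.
\end{proof}

The following regularity criterion does not restrict the number of sheets.

\begin{lemma}\label{L:reg}
There are $\e_0,r_0>0$ with the following property. If $r\leq r_0$, $T-r^2/2\leq t<T$, and
\[
\frac1r\int_{T-r^2}^t\int_{\G\cap B_r(x_0)}\kappa^2\leq\e\leq\e_0,
\qquad\text{then}\qquad r\int_{\G(t)\cap B_{r/4}(x_0)}\kappa^2\leq C(\e+r).
\]
\end{lemma}

\begin{proof}
Let $x_0=0$. Choose $t_0\in[T-r^2,T-3r^2/4]$ with
$\int_{\G(t_0)\cap B_r}\kappa^2\leq4\e/r$. We integrate \eqref{tc} from $t_0$, with a
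cutoff between $B_{r/2}$ and $B_r$. By \eqref{apr} and the Cauchy--Schwarz inequality, at
all times in $[t_0,t]$,
\[
\int_{\G\cap B_{r/2}}|\kappa|\leq\vartheta:=C(\sqrt\e+r)
+C\int_{T-r^2}^T\big(\omega^2+\|u_s\|_{L_2}^2\big).
\]
The number $\vartheta$ is as small as we wish if $\e_0$ and $r_0$ are small. Then
$\G\cap B_{r/2}$ contains no closed curve, and on each of its arcs $\kappa=\theta_s$ for a
function $\theta$ with $|\theta|\leq\vartheta$.

Let $\phi$ be a cutoff between $B_{r/4}$ and $B_{r/2}$, and let $\psi:=\phi^4$. From
$\int\psi\kappa^4=-\int\theta(\psi\kappa^3)_s$ we get
\[
\int_\G\psi\kappa^4\leq C\vartheta^2\Big(\int_\G\psi\kappa_s^2
+r^{-2}\int_\G\phi^2\kappa^2\Big).
\]
On the other hand, $y:=\int_\G\psi\kappa^2$ satisfies
\begin{align*}
y'&=\int_\G\big(2\psi\kappa_sV_s+2\psi_s\kappa V_s-\psi\kappa^3V+\kappa^2V\p_\mn\psi\big)\\
&\leq-\int_\G\psi\kappa_s^2+C\int_\G\psi\kappa^4+C\omega^2y+C\|u_s\|_{L_2}^2
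+Cr^{-2}\int_\G\phi^2\kappa^2.
\end{align*}
For small $\vartheta$ the quartic term is absorbed. Gronwall's lemma and \eqref{apr} give
$y(t)\leq C(\e/r+1)$.
\end{proof}

\section{Blow-up analysis}\label{SEC:4}

In this section we fix a point, which we take to be the origin. We set $\tau:=T-t$ and
$\wt\G(t):=\G(t)/\sqrt\tau$, and denote the curvature of $\wt\G$ by $\wt\kappa$.

\subsection*{Tangent flows}

\begin{prop}\label{P:3}
One of the following holds as $t\to T$.
\begin{itemize}
\item[(a)] $\G(t)$ stays away from a neighborhood of the origin.
\item[(b)] Some components of $\wt\G(t)$ converge to $\p B_{\sqrt2}$ in the Hausdorff
distance. All other components of $\G(t)$ stay away from a neighborhood of the origin.
\item[(c)] There are an integer $N\geq1$ and a smooth function $\alpha$ with
$\tau\dot\alpha\to0$ such that $e^{-i\alpha(t)}\wt\G(t)$ converges in
${\rm C}^1_{\rm loc}$ to $N$ copies of the real axis. Moreover, with
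$\sfL_r:=e^{i\alpha(T-r^2)}\R$, for every $K$,
\begin{equation}\label{slab}
\sup\big\{\dist(x,\sfL_r):\ x\in\G(t)\cap B_{Kr},\ T-r^2\leq t<T\big\}=o(r)
\quad\text{as $r\to0$.}
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
We use \eqref{mono} with $x_0=0$ and $T'=T$. By \eqref{apr}, $\int_\G\rho$ has a limit
$\Theta$, and
\[
q(t):=\int_{\wt\G(t)}\Big(\wt\kappa-\frac{x\cdot\mn}2\Big)^2e^{-|x|^2/4}
\]
is integrable with respect to ${\rm d}t/\tau$. Hence there is a set of \emph{good times},
whose complement has finite measure for ${\rm d}t/\tau$, along which $q\to0$. For every $t$
there is then a good time $t'\leq t$ with $(T-t')/(T-t)\to1$. By \eqref{avoid}, for every
$K$,
\begin{equation}\label{near}
\text{$\wt\G(t)\cap B_K$ lies in an $o(1)$-neighborhood of $\wt\G(t')$.}
\end{equation}

Along good times, the length of $\wt\G$ and $\int\wt\kappa^2$ are locally bounded. A
subsequence thus converges in ${\rm C}^1_{\rm loc}$ to a family of complete solutions of
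$\kappa=x\cdot\mn/2$. This family has locally finite length, no transversal crossing, and
Gaussian length $\Theta$. By the classification of Abresch and Langer \cite{AL86}, every
such solution is a line through the origin, the circle $\p B_{\sqrt2}$, or a curve that
crosses itself. Therefore the limit is empty, a multiple of one line, or a multiple of the
circle. By \eqref{near}, the same type occurs along all sequences of good times.

If the limit is empty, then (a) follows from \eqref{clear}.

Suppose that the limit is the circle. At late good times $\wt\G\cap B_5$ consists of closed
curves that are ${\rm C}^1$-close to it. By \eqref{near} and continuity, these same
components stay in an $o(1)$-neighborhood of the circle, and enclose the origin, at all
later times. The other components avoid $B_{4\sqrt\tau}$, and (b) follows from
\eqref{clear}.

Suppose that the limit is a line. Its multiplicity is $N=\Theta$. For every $K$, the
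integral $\int_{\wt\G\cap B_K}(x\cdot\mn)^2$ is bounded, and it tends to zero along good
times. Consequently the integral of $\int_{\wt\G\cap B_K}\wt\kappa^2$ with respect to
${\rm d}t/\tau$ tends to zero on late time intervals of bounded logarithmic length.
Lemma~\ref{L:reg} with $r=4K\sqrt\tau$ shows that
$\int_{\wt\G(t)\cap B_K}\wt\kappa^2\to0$ along \emph{all} times. By \eqref{near} and the
value of $\Theta$, every subsequential limit of $\wt\G(t)$ is an $N$-fold line through the
origin.

Thus there are lines $\sfL_r$ such that $\G(T-r^2)/r$ is $o(1)$-close in
${\rm C}^1_{\rm loc}$ to $N$ copies of $\sfL_r$. Let $x\in B_{Kr}$ have distance at least
$\eta r$ from $\sfL_r$. Fix $A>\max\{K,4/\eta,4\}$, and let $y$ be the point on the same
side of $\sfL_r$ and on the same normal as $x$, at distance $Ar$ from $\sfL_r$. By
\eqref{avoid},
\[
\dist(y,\G(t))\geq Ar-\frac{2r}A-o(r)>|y-x|,\qquad T-r^2\leq t<T.
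\]
So $x\notin\G(t)$, which proves \eqref{slab}. It follows that the angle between $\sfL_r$
and $\sfL_{r'}$ is $o(1)$ for $r/2\leq r'\leq r$. We obtain $\alpha$ by interpolating
between the directions at $r=2^{-j}$. This changes each $\sfL_r$ by an angle $o(1)$, and so
it does not affect \eqref{slab}.
\end{proof}

For the rest of this section we assume that (c) holds.

\subsection*{The distance between two sheets}

Fix a large number $A$ and a cutoff function $\zeta\in{\rm C}^\infty_c(-A,A)$ such that
$\Psi(\xi):=\zeta(\xi)^2e^{-\xi^2/4}$ satisfies
\begin{equation}\label{Psi}
\int_\R\Psi\,{\rm d}\xi=1,\qquad
\int_\R\frac{(\Psi'+\xi\Psi/2)^2}\Psi\,{\rm d}\xi
=4\int_\R\zeta'^2e^{-\xi^2/4}\,{\rm d}\xi\leq\frac18.
\end{equation}
In the frame rotating with $\alpha$, and for $t$ close to $T$, the $N$ sheets are graphs
$f_1<\dots<f_N$ over $|x|\leq A\sqrt\tau$ with $|f_j|/\sqrt\tau+|\p_xf_j|\to0$ uniformly.
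They solve
\[
\p_tf_j=\p_x\arctan\p_xf_j+\sigma_ju_j\sqrt{1+(\p_xf_j)^2}-\dot\alpha(x+f_j\p_xf_j).
\]
Here $u_j$ is the value of $u$ on the $j$-th sheet, and $\sigma_j=1$ if $E$ lies just below
this sheet, $\sigma_j=-1$ otherwise. The signs $\sigma_j$ alternate. For $j<k$, the
distance $h:=f_k-f_j>0$ satisfies
\begin{equation}\label{heq}
h_t=(ah_x)_x-\dot\alpha(\bar fh)_x+\cF,
\end{equation}
where $a\to1$ uniformly, $\bar f:=(f_j+f_k)/2$, and
\[
\cF:=\sigma_ku_k\sqrt{1+(\p_xf_k)^2}-\sigma_ju_j\sqrt{1+(\p_xf_j)^2}.
\]

\begin{lemma}\label{L:thick}
There is no function $G\geq0$, square integrable in $(x,t)$, such that
$\cF\geq-Gh-\omega|h_x|$ for $|x|\leq A\sqrt\tau$ and all $t$ close to $T$.
\end{lemma}

\begin{proof}
Suppose that $G$ exists. Let $\lambda:=\log h$ and
$\varrho:=\tau^{-1/2}\Psi(x/\sqrt\tau)$, so that $\varrho_t=(x\varrho)_x/(2\tau)$. By
\eqref{heq},
\[
\ddt\int\lambda\varrho\,{\rm d}x=\int\Big[a\lambda_x^2\varrho
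-\lambda_x\Big(a\varrho_x+\frac{x\varrho}{2\tau}\Big)
-\dot\alpha(\bar f_x+\bar f\lambda_x)\varrho+\frac{\cF}h\varrho\Big]{\rm d}x.
\]
After inserting the bound for $\cF$, there are three terms that are linear in $\lambda_x$.
We absorb each of them into $\lambda_x^2\varrho/4$ by Young's inequality. Using
\eqref{Psi}, $a\to1$, $\tau\dot\alpha\to0$, and $\int\Psi'^2/\Psi<\infty$, we obtain, for
$t$ close to $T$,
\[
\ddt\int\lambda\varrho\,{\rm d}x\geq-\frac1{4\tau}-\omega^2
-C\tau^{-1/4}\|G(\cdot,t)\|_{L_2}.
\]
The last two terms are integrable in time. Hence
$\int\lambda\varrho\,{\rm d}x\geq\frac14\log\tau-C$. But $h\leq\sqrt\tau$ implies
$\int\lambda\varrho\,{\rm d}x\leq\frac12\log\tau$, and this is a contradiction as
$\tau\to0$.
\end{proof}

\begin{lemma}\label{L:two}
We have $N\leq2$.
\end{lemma}

\begin{proof}
Otherwise we take $j=1$ and $k=3$, so that $\sigma_j=\sigma_k$. Let $g_1$ and $g_3$ be the
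values of the function $g$ from Lemma~\ref{L:A} on these two sheets. Then
\[
|\cF|\leq2|u_3-u_1|+\omega|h_x|\leq2(g_1+g_3)h+\omega|h_x|.
\]
Since $\|g\|_{L_2(\G)}\leq Cv$, this contradicts Lemma~\ref{L:thick}.
\end{proof}

\subsection*{Exclusion of tips}

Let $\phi$ be a radial cutoff between $B_1$ and $B_2$. We measure the number of sheets at
scale $r$ by
\[
\mu(r,t):=\frac1{mr}\int_{\G(t)}\phi(x/r)^2,\qquad m:=\int_\R\phi(\xi,0)^2\,{\rm d}\xi.
\]
By Proposition~\ref{P:3}\,(c), $\mu(K\sqrt\tau,t)\to N$ for every $K>0$.

\begin{lemma}\label{L:full}
There are $\delta,c\in(0,1)$ and $r_1>0$ with the following property. If $r\leq r_1$,
$T-\delta r^2/2\leq t'\leq t<T$, and $\mu(r,t)\geq N-\delta$, then
\[
\int_{\G(t')\cap B_{cr}}\kappa^2\leq\frac Cr.
\]
\end{lemma}

\begin{proof}
With $\phi_r:=\phi(\cdot/r)$ we have, by \eqref{apr},
\[
\ddt\int_\G\phi_r^2=\int_\G\big(\phi_r^2\kappa V+2\phi_rV\p_\mn\phi_r\big)
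\leq-\frac12\int_{\G\cap B_r}\kappa^2+Cr\omega^2+\frac Cr.
\]
We integrate over $[T-\delta r^2,t]$. Since $\mu(r,T-\delta r^2)\to N$ as $r\to0$, we get
\[
\frac1r\int_{T-\delta r^2}^{t}\int_{\G\cap B_r}\kappa^2\leq C_1\delta+o(1),
\]
with $C_1$ independent of $\delta$. Fix $\delta$ with $2C_1\sqrt\delta\leq\e_0$. For small
$r$, Lemma~\ref{L:reg} then applies at time $t'$ with the radius $\sqrt\delta\,r$.
\end{proof}

Let $\ell(t)$ be the largest $r\leq r_1$ with $\mu(r,t)\geq N-\delta$. Then
$\ell(t)/\sqrt\tau\to\infty$, and Lemma~\ref{L:full} gives
\begin{equation}\label{ell}
\int_{\G(t)\cap B_{c\ell(t)}}\kappa^2\leq\frac C{\ell(t)}
\end{equation}
for $t$ close to $T$. One should think of $\ell(t)$ as the distance to the nearest tip. If
$N=2$, we set $\sigma:=\sigma_2=-\sigma_1$. Thus $\sigma=1$ if the film between the two
sheets belongs to $E$, and $\sigma=-1$ otherwise. By continuity, $\sigma$ does not depend
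on $t$ near $T$.

\begin{lemma}\label{L:tip}
If $\ell(t)\to0$ as $t\to T$, then $N=2$, and $\sigma u\to+\infty$ uniformly on
$\G(t)\cap B_{2A\sqrt\tau}$.
\end{lemma}

\begin{proof}
Set $k(r,t):=\int_{\G(t)\cap B_r}\kappa$. Given $M>1$, we call a radius $r$
\emph{$M$-flat} at time $t$ if
\[
\int_{\G(t)\cap(B_{Mr}\setminus B_{r/M})}|\kappa|\leq\frac1M.
\]
By Proposition~\ref{P:2} and Fubini's theorem, the radii that are not $M$-flat have measure
at most $CM\log M$ for ${\rm d}r/r$.

\smallskip
\noindent\emph{Claim.} There are $M>1$ and $r_2\in(0,r_1)$ such that, for $t$ close to $T$,
the existence of an $M$-flat radius $r\in(\ell(t),r_2)$ implies $N=2$ and
$\sigma k(r,t)\geq1$.
\smallskip

Consider sequences $M_j\to\infty$, $t_j\to T$, and $M_j$-flat radii $r_j\to0$ with
$r_j>\ell(t_j)$. It suffices to show that $N=2$ and that $\sigma k(r_j,t_j)\geq1$ along a
subsequence. Note that $t_j\geq T-r_j^2$ for large $j$. We rescale $\G(t_j)$ by $1/r_j$
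and rotate $\sfL_{r_j}$ onto the real axis. The total curvature then tends to zero on
compact subsets of $\R^2\setminus\{0\}$. By \eqref{slab} and \eqref{apr}, a subsequence
converges there in ${\rm C}^1$ to $m_+$ copies of the positive half-axis and $m_-$ copies
of the negative half-axis. Since $\mu(r_j,t_j)<N-\delta$, we have
\begin{equation}\label{count}
m_++m_-<2N.
\end{equation}
By \eqref{slab}, the interface does not pass through the two points at distance $r_j$ from
the origin on the normal to $\sfL_{r_j}$ after time $T-r_j^2$. At that time, these points
are separated by $N$ sheets. Hence $m_\pm\equiv N$ modulo $2$. For $N=1$ this contradicts
\eqref{count}.

Thus $N=2$ and $m_++m_-\leq2$. We assume that $\sigma=1$, the other case being symmetric.
Then the points just mentioned lie outside of $E$. There are two cases.

Suppose first that $\G(t_j)\cap B_{r_j}$ contains no closed curve. This set is not empty.
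So it is a single arc, and both of its ends converge to the same half-axis. Together with a
short arc of $\p B_{r_j}$ it bounds $E\cap B_{r_j}$, and the two corner angles tend to
$\pi/2$. The Gauss--Bonnet formula gives $k(r_j,t_j)\to\pi$.

Otherwise, along a subsequence, one fixed component $\gamma$ satisfies
$\gamma(t_j)\subset B_{r_j}$. Let $r$ be small and fixed. By \eqref{clear},
$\gamma(T-r^2)$ meets $B_{4r}$, so it contains at least one of the two sheets. If it
contained only one, it would separate the two points at distance $r$ from the origin on the
normal to $\sfL_r$. By \eqref{slab} it would do so until time $T$, which is impossible. So
$\gamma$ contains both sheets, and by \eqref{clear} all other components stay outside of
$B_{2r}$. Hence $E(t_j)\cap B_{r_j}$ is the interior of $\gamma(t_j)$, and
$k(r_j,t_j)=2\pi$. This proves the claim.

\smallskip
As $\ell(t)\to0$, there are $M$-flat radii in $(\ell(t),r_2)$ for $t$ close to $T$.
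Therefore $N=2$. Let $\bar R$ be such that $\G(t)\subset B_{\bar R}$ for all $t$. Since
$|k|\leq C$, and $\sigma k\geq1$ on $(c\ell,\bar R)$ outside of a set of bounded
logarithmic measure,
\begin{equation}\label{log}
\sigma\int_\G\kappa(y)\log\frac{\bar R}{\max\{|y|,c\ell\}}
=\int_{c\ell}^{\bar R}\sigma k(r,t)\,\frac{{\rm d}r}r\geq\log\frac1\ell-C.
\end{equation}
Let $x\in\G\cap B_{2A\sqrt\tau}$, so that $|x|\leq c\ell/2$ for $t$ close to $T$. The
function
\[
y\mapsto\log\frac{\max\{|y|,c\ell\}}{|x-y|}
\]
is bounded outside of $B_{c\ell}$. By \eqref{apr}, its norm in $L_2(\G\cap B_{c\ell})$ is
at most $C\sqrt\ell$. By Proposition~\ref{P:2} and \eqref{ell}, its integral against
$\kappa$ is therefore bounded. With \eqref{log} we obtain
$2\pi\sigma S\kappa(x)\geq\log(1/\ell)-C$. Since $u-S\kappa$ is bounded on $\G$, the lemma
follows.
\end{proof}

\begin{prop}\label{P:4}
In case {\rm (c)} we have $N\leq2$, and there is $r>0$ such that
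$\int_{\G(t)\cap B_r}\kappa^2$ is bounded as $t\to T$.
\end{prop}

\begin{proof}
The bound on $N$ is Lemma~\ref{L:two}. If $\ell(t)\to0$, then Lemma~\ref{L:tip} shows that
$N=2$ and that, for $t$ close to $T$,
\[
\cF=\sigma u_2\sqrt{1+(\p_xf_2)^2}+\sigma u_1\sqrt{1+(\p_xf_1)^2}\geq0.
\]
This contradicts Lemma~\ref{L:thick}. Hence there are $r_*>0$ and $t_j\to T$ with
$\ell(t_j)\geq r_*$. We apply Lemma~\ref{L:full} with $r=\ell(t_j)$ and $t=t_j$. It gives
$\int_{\G(t')\cap B_{cr_*}}\kappa^2\leq C/r_*$ for all $t'\in[T-\delta r_*^2/2,t_j]$, and
we let $j\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{MT1}}\label{SEC:5}

We apply Proposition~\ref{P:3} at every point of the plane. Case (b) occurs at no more than
$n$ points. Let $\G^{\rm e}$ consist of the components that shrink to these points, and let
$\G^{\rm r}$ consist of the others. Then (i) holds, and $\G^{\rm r}$ stays away from these
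points. It is not empty because $|E(t)|\geq|E(0)|$. By Proposition~\ref{P:4}, a covering
argument, and Proposition~\ref{P:2},
\begin{equation}\label{H2}
\sup_{t<T}\int_{\G^{\rm r}(t)}(\kappa^2+V^2)<\infty.
\end{equation}

It remains to improve the regularity, uniformly with respect to the distance between the
sheets. By Proposition~\ref{P:2}, the quantities $u_\infty$ and $\int_\G|V|$ are bounded.
So the contribution of $\G^{\rm e}$ to $u=u_\infty-SV$ is bounded near $\G^{\rm r}$,
together with all of its spatial derivatives. By \eqref{H2} and \eqref{apr}, $u$ is bounded
in ${\rm C}^{1/2}$ on $\G^{\rm r}$.

Again by \eqref{H2}, there is a fixed length such that every arc of $\G^{\rm r}$ of this
length is a graph with small slope and bounded ${\rm C}^{1,1/2}$-norm. The area swept per
unit time is bounded, so the arc remains a graph over the same line for a fixed time. These
graphs solve
\begin{equation}\label{graph}
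f_t=\frac{f_{xx}}{1+f_x^2}\pm u\sqrt{1+f_x^2}.
\end{equation}
The interior Schauder estimates for coefficients that are H\"older continuous in $x$,
uniformly in $t$ \cite{Br69}, bound $f$ in ${\rm C}^{2,1/2}$.

Suppose now that $\G^{\rm r}$ is bounded in ${\rm C}^{j+2,1/2}$, and that
$u|_{\G^{\rm r}}$ is bounded in ${\rm C}^{j,1/2}$, for some $j\geq0$. Then $V$ is bounded
in ${\rm C}^{j,1/2}$. We split $V$ by a partition of unity into pieces supported on short
arcs. By the Plemelj--Privalov theorem \cite{Mu53}, the single layer potential of each
piece is bounded in ${\rm C}^{j+1,1/2}$ up to the arc, on either side of it. Since
$\G^{\rm r}$ is embedded, every other sheet near this arc lies on one side of it. Thus
$u|_{\G^{\rm r}}$ is bounded in ${\rm C}^{j+1,1/2}$, and \eqref{graph} bounds
$\G^{\rm r}$ in ${\rm C}^{j+3,1/2}$.

By induction, $\kappa$, $V$, and all of their derivatives in $s$ are bounded on
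$\G^{\rm r}$. Hence the parametrization $X$ converges in ${\rm C}^\infty$ to an immersion.
At each point of the limit, the number of preimages is the integer $N$ of
Proposition~\ref{P:3}\,(c), and so it is at most two. A smooth limit of embedded curves has
no transversal crossing. This proves (ii). \qed

\section{Proof of Theorem~\ref{MT2}}\label{SEC:6}

Let $Q=0$, and assume that no collision occurs. By Theorem~\ref{MT1}, we may suppose that
the solution is smooth on $[0,\infty)$, after shifting the time past the last extinction.
In this section the constants do not depend on $t$. By \eqref{energy} we have $L'=-\cD$,
so that $\int_0^\infty\cD\,{\rm d}t<\infty$.

Since $R'=\omega$, estimate \eqref{sup2} gives $R\leq C(1+t)^2$. At times when
$\cD\leq1$, estimates \eqref{sup2} and \eqref{ent} then give $\log Z\leq C\log(2+t)$. Let
$\bar\kappa$ be the mean of $\kappa$ on $\G$. Then $\kappa-\bar\kappa=u-\bar u-V$, and
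\eqref{osc} yields
\begin{equation}\label{poinc}
\|\kappa-\bar\kappa\|_{L_2(\G)}^2\leq C\cD\log(2+t)\qquad\text{whenever $\cD\leq1$.}
\end{equation}

We now follow \cite{JMPS23}. The quantitative Alexandrov inequality proved there states
that bounded planar ${\rm C}^2$-sets with a given area and with bounded perimeter satisfy
\[
\min_{d\geq1}|L-P_d|\leq C\|\kappa-\bar\kappa\|^2_{L_2(\G)},
\]
where $P_d:=2\sqrt{\pi d|E|}$ is the perimeter of $d$ equal discs. As $\cD$ is integrable,
there are times $t_j\to\infty$ with $\cD(t_j)\log t_j\to0$. Hence $L$ decreases to one of
the numbers $P_d$. For large $t$ we obtain
\[
L-P_d\leq C\cD\log(2+t)=-CL'\log(2+t),
\]
this being trivial when $\cD>1$. Consequently $L-P_d\leq Ce^{-\sqrt t}$. Since
\[
\int_t^{t+1}\int_\G|V|\leq C\big(L(t)-P_d\big)^{1/2},
\]
the sets $E(t)$ converge in $L_1(\R^2)$.

At the times $t_j$ we have $\|\kappa-\bar\kappa\|_{L_2}\to0$. Every component $\gamma$
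therefore satisfies
\[
\pm2\pi=\int_\gamma\kappa=\bar\kappa\,\kH^1(\gamma)+o(1).
\]
So all components have the same sign, which is positive because it is positive for an
outermost one. Up to translations, each of them converges in ${\rm C}^1$ to a circle, and
these circles have the same radius. The limit of $E(t)$ is thus a union of disjoint discs
of equal radius. \qed

\appendix

\section{A pointwise estimate for the single layer potential}\label{SEC:A}

For a function $\psi$ on $\G$ and $z\in\G$, set
\[
\mathcal C^*\psi(z):=\sup_{r>0}\Big|\int_{\G\setminus B_r(z)}\frac{\psi(y)}{z-y}\Big|,
\qquad
\mathcal M\psi(z):=\sup_{r>0}\frac1r\int_{\G\cap B_r(z)}|\psi|.
\]
We use the following theorem of David \cite{Da84}. If a rectifiable curve has length at
most $C_0r$ in every disc of radius $r$, then $\mathcal C^*$ is bounded on $L_2$ of this
curve, with a norm that depends only on $C_0$.

\begin{lemma}\label{L:A}
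Let $\G$ be a union of $n$ disjoint smooth closed curves with
$\kH^1(\G\cap B_r(x))\leq C_0r$ for all $x$ and $r$. Let $V$ be smooth, and let
$u=u_\infty-SV$. Then there is a function $g\geq0$ on $\G$ such that
\[
|u(z)-u(z')|\leq|z-z'|\big(g(z)+g(z')\big)\quad\text{for $z,z'\in\G$,}\qquad
\|g\|_{L_2(\G)}\leq C\|V\|_{L_2(\G)},
\]
where $C$ depends only on $C_0$ and $n$. In particular,
$\|u_s\|_{L_2(\G)}\leq2C\|V\|_{L_2(\G)}$.
\end{lemma}

\begin{proof}
Joining the components by $n-1$ segments, we see that $\G$ is contained in a single curve
to which David's theorem applies. Thus $\mathcal C^*$ is bounded on $L_2(\G)$. The operator
$\mathcal M$ is dominated by $C_0$ times the centered maximal operator of arc length, and
so it is bounded on $L_2(\G)$ as well.

Let $d:=|z-z'|$. We have
\[
2\pi\big(u(z')-u(z)\big)=\int_\G\log\frac{|z'-y|}{|z-y|}\,V(y).
\]
For $|y-z|\geq2d$, the kernel equals
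\[
\operatorname{Re}\frac{z'-z}{z-y}+O\Big(\frac{d^2}{|z-y|^2}\Big).
\]
This region contributes at most $d\,\mathcal C^*V(z)+Cd\,\mathcal MV(z)$. For $|y-z|<2d$,
the modulus of the kernel is at most
\[
\log\frac{3d}{|z-y|}+\log\frac{3d}{|z'-y|}.
\]
This region contributes at most $Cd(\mathcal MV(z)+\mathcal MV(z'))$. We may therefore take
$g:=C(\mathcal C^*V+\mathcal MV)$. Finally, $|u_s|\leq2g$ at every Lebesgue point of $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL86} U.~Abresch and J.~Langer, \emph{The normalized curve shortening flow and
homothetic solutions}, J. Differential Geom. 23 (1986), 175--196.

\bibitem{ABB96} R.~Almgren, A.~Bertozzi, and M.~P. Brenner, \emph{Stable and unstable
singularities in the unforced Hele-Shaw cell}, Phys. Fluids 8 (1996), 1356--1370.

\bibitem{Al91} S.~J. Altschuler, \emph{Singularities of the curve shrinking flow for space
curves}, J. Differential Geom. 34 (1991), 491--514.

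\bibitem{Am93} H.~Amann, \emph{Nonhomogeneous linear and quasilinear elliptic and parabolic
boundary value problems}, Teubner-Texte Math. 133, Teubner, 1993, 9--126.

\bibitem{An91} S.~Angenent, \emph{Parabolic equations for curves on surfaces. II}, Ann. of
Math. 133 (1991), 171--215.

\bibitem{Br69} A.~Brandt, \emph{Interior Schauder estimates for parabolic differential-
(or difference-) equations via the maximum principle}, Israel J. Math. 7 (1969), 254--262.

\bibitem{BG80} H.~Brezis and T.~Gallou\"et, \emph{Nonlinear Schr\"odinger evolution
equations}, Nonlinear Anal. 4 (1980), 677--681.

\bibitem{CL21} A.~Chambolle and T.~Laux, \emph{Mullins--Sekerka as the Wasserstein flow of
the perimeter}, Proc. Amer. Math. Soc. 149 (2021), 2943--2956.

\bibitem{Ch93} X.~Chen, \emph{The Hele-Shaw problem and area-preserving curve-shortening
motions}, Arch. Rational Mech. Anal. 123 (1993), 117--151.

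\bibitem{CR92} X.~Chen and F.~Reitich, \emph{Local existence and uniqueness of solutions of
the Stefan problem with surface tension and kinetic undercooling}, J. Math. Anal. Appl. 164
(1992), 350--362.

\bibitem{CENV18} P.~Constantin, T.~Elgindi, H.~Nguyen, and V.~Vicol, \emph{On singularity
formation in a Hele-Shaw model}, Comm. Math. Phys. 363 (2018), 139--171.

\bibitem{CP93} P.~Constantin and M.~Pugh, \emph{Global solutions for small data to the
Hele-Shaw problem}, Nonlinearity 6 (1993), 393--415.

\bibitem{DNP10} S.~Dai, B.~Niethammer, and R.~L. Pego, \emph{Crossover in coarsening rates
for the monopole approximation of the Mullins--Sekerka model with kinetic drag}, Proc. Roy.
Soc. Edinburgh Sect. A 140 (2010), 553--571.

\bibitem{DM14} M.~C. Dallaston and S.~W. McCue, \emph{Corner and finger formation in
Hele-Shaw flow with kinetic undercooling regularisation}, European J. Appl. Math. 25
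(2014), 707--727.

\bibitem{Da84} G.~David, \emph{Op\'erateurs int\'egraux singuliers sur certaines courbes du
plan complexe}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984), 157--189.

\bibitem{ES97} J.~Escher and G.~Simonett, \emph{Classical solutions for Hele-Shaw models
with surface tension}, Adv. Differential Equations 2 (1997), 619--642.

\bibitem{GH86} M.~Gage and R.~S. Hamilton, \emph{The heat equation shrinking convex plane
curves}, J. Differential Geom. 23 (1986), 69--96.

\bibitem{Gr87} M.~A. Grayson, \emph{The heat equation shrinks embedded plane curves to
round points}, J. Differential Geom. 26 (1987), 285--314.

\bibitem{Hu90} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean
curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{JMPS23} V.~Julin, M.~Morini, M.~Ponsiglione, and E.~Spadaro, \emph{The asymptotics
of the area-preserving mean curvature and the Mullins--Sekerka flow in two dimensions},
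Math. Ann. 387 (2023), 1969--1999.

\bibitem{LS95} S.~Luckhaus and T.~Sturzenhecker, \emph{Implicit time discretization for the
mean curvature flow equation}, Calc. Var. Partial Differential Equations 3 (1995),
253--271.

\bibitem{MW25} B.-V. Matioc and Ch.~Walker, \emph{A potential theory approach to the
capillarity-driven Hele-Shaw problem}, arXiv:2508.15491.

\bibitem{Mo64} J.~Moser, \emph{A Harnack inequality for parabolic differential equations},
Comm. Pure Appl. Math. 17 (1964), 101--134.

\bibitem{Mu53} N.~I. Muskhelishvili, \emph{Singular Integral Equations}, Noordhoff, 1953.

\bibitem{PS16} J.~Pr\"uss and G.~Simonett, \emph{Moving Interfaces and Quasilinear
Parabolic Evolution Equations}, Birkh\"auser, 2016.

\bibitem{PSZ13} J.~Pr\"uss, G.~Simonett, and R.~Zacher, \emph{Qualitative behavior of
solutions for thermodynamically consistent Stefan problems with surface tension}, Arch.
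Ration. Mech. Anal. 207 (2013), 611--667.

\bibitem{Ro05} M.~R\"oger, \emph{Existence of weak solutions for the Mullins--Sekerka
flow}, SIAM J. Math. Anal. 37 (2005), 291--301.

\bibitem{So95} H.~M. Soner, \emph{Convergence of the phase-field equations to the
Mullins--Sekerka problem with kinetic undercooling}, Arch. Rational Mech. Anal. 131 (1995),
139--197.

\end{thebibliography}

\end{document}
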